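\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\GG}{\mathbf{G}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\begin{document}

\title[One number field for hyperbolic Coxeter polytopes]{Hyperbolic Coxeter polytopes of dimension at least five are defined over one number field}
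\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Gram matrices of all finite volume Coxeter polytopes in $\HH^n$, $n\geqslant 5$, arithmetic or not, have their entries in a single number field. Hence these polytopes have only finitely many trace fields and only finitely many dihedral angles. The proof rests on a volume rigidity theorem for acute-angled polyhedra in $\HH^3$.
\end{abstract}

\maketitle

\section{Introduction}

This paper has two aims. The first is to show that finiteness of the set of ground fields of hyperbolic reflection groups has a geometric cause and does not need arithmeticity (Theorem~\ref{thA}). The second is to prove the rigidity theorem for $3$-dimensional polyhedra on which this depends (Theorem~\ref{thB}).

A polytope in $\HH^n$ is \emph{acute-angled} if its dihedral angles are at most $\pi/2$, and it is a \emph{Coxeter polytope} if they have the form $\pi/m$ with integers $m\geqslant2$. All polytopes below have finite volume. By Nikulin \cite{Nik07} and Agol, Belolipetsky, Storm and Whyte \cite{ABSW08}, maximal arithmetic reflection groups fall into finitely many conjugacy classes. In particular, arithmetic Coxeter polytopes have finitely many ground fields.

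For an arbitrary Coxeter polytope the role of the ground field is played by the \emph{trace field} of its reflection group, which is generated by the cyclic products of the Gram matrix \cite{Vin71}. For $n=2,3$ the dihedral angles can be arbitrarily small, and infinitely many trace fields occur; for $n=3$ they occur already among right-angled polyhedra \cite{BD23}. For $n=4,5$, Bogachev, Douba and Raimbault \cite{BDR23} found infinitely many commensurability classes of compact Coxeter polytopes. They asked whether compact Coxeter polytopes of a given dimension $n\geqslant4$ can have infinitely many trace fields \cite[Question 1.5]{BDR23}, and they noted that even the existence of arbitrarily small dihedral angles is open there.

Answers have been available in high dimensions. Bredon \cite{Bre25} showed that all dihedral angles are at least $\pi/6$ if $n\geqslant32$; no Coxeter polytope is known in that range. Compact quasi-arithmetic polytopes of dimension $n\geqslant14$ have finitely many trace fields, by results of Vinberg (see \cite{DK22}). We answer both questions in all dimensions $n\geqslant5$, for compact and non-compact polytopes alike.

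\begin{maintheorem}\label{thA}
There is a number field that contains all entries of the Gram matrix of every finite volume Coxeter polytope in $\HH^n$, for every $n\geqslant5$.
\end{maintheorem}

\begin{corollary}\label{cor}
Reflection groups of finite covolume in $\HH^n$, $n\geqslant5$, have only finitely many trace fields. There is an absolute constant $m_*$ such that all dihedral angles of their fundamental polytopes are at least $\pi/m_*$.
\end{corollary}

\begin{remark}
We do not settle the case $n=4$, and we do not compute the field. The hypothesis $n\geqslant5$ is used in Proposition~\ref{p:thin} and, more seriously, in Proposition~\ref{p:four}, which needs facets of dimension at least $4$.
\end{remark}

The second result requires some notation. Equip $M_2(\C)$ with the quadratic form $\det$. Its unit vectors are the elements of $\SL_2(\C)$. The group $\GG=\SL_2(\C)\times\SL_2(\C)$ acts by $(a,b)\cdot u=aub^{-1}$, and this gives all of $\SO_4(\C)$. It also acts on $X=\HH^3\times\HH^3$, preserving the closed form
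$$\omega=\tfrac12(\vol_+-\vol_-),$$
where $\vol_\pm$ are the volume forms of the two factors. For $u\in\SL_2(\C)$ put $Y(u)=\{(uy,y)\mid y\in\HH^3\}$. This submanifold is totally geodesic, and $\omega$ vanishes on it.

Let $Q\subset\HH^3$ be an acute-angled polyhedron with faces $Q_i$ and dihedral angles $\theta_{ij}$. A \emph{complex realization} of $Q$ is a family $u=(u_i)$ in $\SL_2(\C)$ such that
\begin{itemize}
\item[1)] $(u_i,u_j)=-\cos\theta_{ij}$ whenever $Q_i$ and $Q_j$ share an edge;
\item[2)] there is an \emph{admissible map}, i.e., a Lipschitz map $f\colon Q\to X$ with $f(Q_i)\subset Y(u_i)$ for all $i$.
\end{itemize}
Its \emph{volume} $\vol(u)=\int_Qf^*\omega$ does not depend on $f$. The unit outer normals of $Q$ form a realization $u^0$ with $\vol(u^0)=\vol(Q)$; see \S\,\ref{ss:real}.

\begin{maintheorem}\label{thB}
Let $Q\subset\HH^3$ be an acute-angled polyhedron of finite volume. Then $\vol(u)\leqslant\vol(Q)$ for every complex realization $u$. If equality holds, then there is $g\in\GG$ with $u_i=\pm g\cdot u_i^0$ for all $i$.
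\end{maintheorem}

\begin{remark}
For a Coxeter polyhedron, Theorem~\ref{thB} is a case of the volume rigidity of representations of lattices, which goes back to Gromov and Thurston; see \cite{Dun99,FK06}. Those proofs use the tiling of $\HH^3$ by copies of $Q$. We need the theorem for faces of Coxeter polytopes. These have angles such as $\arccos\frac13$ and do not tile by reflections, so a different proof is required.
\end{remark}

\begin{remark}
Choosing a face that is outermost from an interior point is Nikulin's method \cite{Nik81}. It was refined by Bogachev \cite{Bog20}, whose passage from the geometry of the outermost edge to arithmetic is our starting point. We apply it to the facets that are moved by a given Galois automorphism. The idea that volume rigidity makes a hyperbolic structure depend rationally on boundary data is due to Dunfield \cite{Dun99}. In the proof of Theorem~\ref{thB}, the scalar curvature identity for a frame field is of the kind used by Nester \cite{Nes89}, and the determinant term in the energy is modelled on the barriers of \cite{CR19}.
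\end{remark}

\subsection*{Organization of the paper}
Geometric estimates and basic facts on realizations are collected in \S\,\ref{s:prelim}. In \S\,\ref{s:A} we deduce Theorem~\ref{thA} and Corollary~\ref{cor} from Theorem~\ref{thB}; the plan is given in \S\,\ref{ss:plan}. Theorem~\ref{thB} is proved in \S\,\ref{s:B}, which is independent of \S\,\ref{s:A}.

\section{Preliminaries}\label{s:prelim}

\subsection{Acute-angled polytopes}
We use the hyperboloid model $\HH^n\subset\R^{n,1}$ with metric $\rho$. The unit outer normal of a facet $A$ is denoted by $e_A$. Faces are said to \emph{meet} if they have a common point in $\HH^n$; ideal points do not count. The following facts on acute-angled polytopes of dimension $n\geqslant2$ are standard \cite{Vin85}.

The normals span $\R^{n,1}$, their Gram matrix is indecomposable, and $(e_A,e_B)\leqslant0$ for $A\ne B$. A set of $k$ facets meets if and only if it is \emph{elliptic}, i.e., has a positive definite Gram matrix. Its intersection is then a face of codimension $k$, and faces are again acute-angled. For $n=3$ an ideal vertex lies on three or four faces. In a Coxeter polytope the facets at an ideal vertex form a parabolic diagram, so their finite labels are at most $6$.

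The \emph{star} $\St(\Phi)$ of a face $\Phi$ is the set of facets meeting $\Phi$. If $\dim\Phi\geqslant2$, their normals span $\R^{n,1}$.

Suppose that facets $F_1,F_2$ of a Coxeter polytope form an angle $\pi/m$ with $m\geqslant7$. Then $R=F_1\cap F_2$ is compact. All other facets meeting $R$ are orthogonal to $F_1$ and $F_2$; we call them the \emph{side facets} of $R$. In particular, $R$ is a Coxeter polytope.

\subsection{Bounds for the outermost facet}
Let $P\subset\HH^n$ be a Coxeter polytope. Fix an interior point $O$ and put $s_A=-(O,e_A)>0$. This is the hyperbolic sine of the distance from $O$ to the hyperplane of $A$.

\begin{lemma}\label{l:kiss}
There is $N_0=N_0(n)$ such that each facet $F$ meets at most $N_0$ facets $B$ with $s_B\leqslant s_F$.
\end{lemma}

\begin{proof}
Put $r_A=s_F/s_A$ and $x_A=r_Ae_A-s_FO$. The points $x_A$ lie in the Euclidean space $O^\perp$, and
$$|x_A-x_B|^2=r_A^2+r_B^2-2r_Ar_B(e_A,e_B)\geqslant r_A^2+r_B^2\qquad(A\neq B).$$
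Let $B\ne F$ be as in the statement, and let $a=|x_B-x_F|$. Then $\sqrt2\leqslant a\leqslant r_B+1$, so $a^2-r_B^2\leqslant2a-1$. For two such facets $B,B'$, the cosine of the angle between $x_B-x_F$ and $x_{B'}-x_F$ is therefore at most
$$\frac{a+a'-1}{aa'}=1-\Bigl(1-\frac1a\Bigr)\Bigl(1-\frac1{a'}\Bigr)\leqslant1-\Bigl(1-\frac1{\sqrt2}\Bigr)^2.$$
Thus the directions of these vectors are uniformly separated.
\end{proof}

For $R=F_1\cap F_2$ as above, let $o$ be the projection of $O$ to the plane of $R$. It lies in $R$, since the side facets are orthogonal to $F_1$ and $F_2$.

\begin{lemma}\label{l:far}
For every $\varepsilon>0$ there is $m_0\geqslant7$ with the following property. Suppose that the angle at $R$ is $\pi/m$ with $m\geqslant m_0$, and that $y\in R$ satisfies $\rho(o,y)\geqslant\varepsilon$. If a ray from $y$ orthogonal to the plane of $R$ hits a facet $G$ disjoint from $R$, then $s_G>\cosh\rho(O,y)$.
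\end{lemma}

\begin{proof}
The set $\{G,F_1,F_2\}$ is not elliptic, so $(e_G,e_{F_k})\leqslant-1/2$ for $k=1$ or $k=2$. Hence the projection of $e_G$ to $\langle e_{F_1},e_{F_2}\rangle$ has length at least $1/(2\sin(\pi/m))>1$. Write
$$e_G=\sinh d\cdot y_G+\cosh d\cdot\nu_G,\qquad O=\cosh h\cdot o+\sinh h\cdot\nu,$$
where $\nu,\nu_G\in\langle e_{F_1},e_{F_2}\rangle$ are unit vectors and $y_G$ is a point in the plane of $R$. Here $d\to+\infty$ as $m\to\infty$.

Since the ray hits $G$, we have $\cosh r\leqslant\coth d$, where $r=\rho(y,y_G)$. So $r\to0$ as $m\to\infty$. With $\tau=\rho(o,y)$,
$$s_G\geqslant\cosh h\,\bigl(\sinh d\cosh\rho(o,y_G)-\cosh d\bigr)\geqslant\cosh h\cosh\tau\Bigl(e^{-r}\sinh d-\frac{\cosh d}{\cosh\varepsilon}\Bigr).$$
The last bracket exceeds $1$ for large $m$, and $\cosh h\cosh\tau=\cosh\rho(O,y)$.
\end{proof}

\subsection{An auxiliary lemma}

\begin{lemma}\label{l:conn}
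There is $\varepsilon>0$ with the following property. Let $R$ be a compact hyperbolic Coxeter polytope of dimension $d\geqslant3$, and let $o\in R$. Then the union $\Omega$ of the facets of $R$ at distance at least $\varepsilon$ from $o$ is connected and meets every facet of $R$.
\end{lemma}

\begin{proof}
Let $\mathcal S$ be the set of the remaining facets. Projecting the normals to $o^\perp$, we see that the Gram matrix of any $k\leqslant5$ members of $\mathcal S$ has all eigenvalues at least $-5\sinh^2\varepsilon$.

Minimal non-elliptic sets of facets of $R$ are Lann\'er diagrams and have order at most $5$. There are finitely many of orders $4$ and $5$. Each one of order $3$ has labels no smaller than those of one of the triangles $(2,3,7)$, $(2,4,5)$, $(3,3,4)$. By the Perron--Frobenius theorem, the least eigenvalues of all these diagrams are bounded above by a negative constant. The same holds for a pair of divergent facets with a third facet joined to it, where the bound is $1-\sqrt5/2$. Also, two divergent pairs cannot be mutually orthogonal. Hence, for small $\varepsilon$, the set $\mathcal S$ is elliptic, or is the orthogonal union of an elliptic set and one divergent pair.

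The union of the facets in $\mathcal S$ is thus empty, contractible, or a union of two disjoint facets. By Alexander duality its complement in $\partial R\cong S^{d-1}$ is connected, and $\Omega$ is the closure of this complement. At most two vertices of $R$ lie outside $\Omega$, while every facet has at least three vertices.
\end{proof}

Fix this $\varepsilon$ and the corresponding $m_0$ from Lemma~\ref{l:far}. An angle $\pi/m$ with $m\geqslant m_0$, and a face of codimension $2$ with such an angle, will be called \emph{thin}.

\subsection{Realizations and their volumes}\label{ss:real}
Identify $\R^{3,1}$ with the Hermitian $2\times2$ matrices with the form $-\det$. The group $\SL_2(\C)$ acts by $x\mapsto gxg^*$. Let $Q$ have unit outer normals $e_i$, and put $u_i^0=\sqrt{-1}\,e_i$. The map $x\mapsto x^{-1}$ is an orientation reversing isometry of $\HH^3$, and $e_ix^{-1}e_i=x-2(x,e_i)e_i$. Hence $x\mapsto(x,x^{-1})$ is admissible for $u^0$ and gives $\vol(u^0)=\vol(Q)$.

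Let $M$ be the double of $Q$ along its boundary, let $\Sigma\subset M$ be the union of the closed edges, and let $M^\circ=M\setminus\Sigma$. This is a hyperbolic manifold. A realization $u$ defines a flat $\HH^3$-bundle over $M^\circ$: glue the trivial bundles over the two halves by $u_i$ along $Q_i$. The monodromy around an edge has trace $-2\cos\theta_{ij}$. So it is a rotation through the cone angle $2\theta_{ij}\leqslant\pi$. Admissible maps are the Lipschitz sections $f$ of this bundle, and
$$\int_Qf^*\omega=\frac12\int_MJ(f),\qquad J(f)=\det df.$$
Sobolev spaces on $M$ are understood as spaces on $M^\circ$.

\begin{lemma}\label{l:cut}
There are locally Lipschitz functions $t_q\colon M\to[0,1]$, $q=1,2,\dots$, equal to $1$ near $\Sigma$ and with supports shrinking to $\Sigma$, such that
$$\|v\nabla t_q\|_{L^2}\leqslant q^{-1}\|v\|_{W^{1,2}}\qquad\text{for all }v\in W^{1,2}(M).$$
If $v\in W^{1,2}(M)$, or if $v\in L^2(M)$ is locally bounded near $\Sigma$, then there are Lipschitz functions $0\leqslant\chi_q\leqslant1$ with compact supports in $M^\circ$ such that $\chi_q\to1$ and $\|v\nabla\chi_q\|_{L^2}\to0$.
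\end{lemma}

\begin{proof}
Let $r$ be the distance to the line of an edge. On a bounded convex part of $Q$, the planar Hardy inequality gives $\int_{r<1/2}v^2/(r\log r)^2\leqslant C\|v\|^2_{W^{1,2}}$. Since $\int_0 dr/(r|\log r|)$ diverges, there are functions $t(r)$, equal to $1$ near $r=0$, with arbitrarily small support and with $|t'r\log r|$ arbitrarily small.

Cover $\Sigma$ by a locally finite family of compact segments. For each segment, multiply such a function by a bump function equal to $1$ near the segment. The term with the gradient of the bump function lives on a set of small volume, so it is small by the Sobolev inequality. Choose the constants with sum at most $1/q$, add the functions, and truncate at $1$.

For $v\in W^{1,2}$, multiply $1-t_q$ by a cutoff in the cusps with bounded gradient. In the other case use that $\Sigma$ has zero capacity.
\end{proof}

\begin{lemma}\label{l:vol}
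Let $f_0$ be a Lipschitz section. Let $f$ be a section that is Lipschitz, or satisfies $df,\nabla df\in L^2(M)$ and $J(f)\in L^1(M)$. Then $\int_MJ(f)=\int_MJ(f_0)$. If the monodromy fixes a point of $\partial\HH^3$, this integral is $0$.
\end{lemma}

\begin{proof}
The geodesic homotopy gives $J(f)-J(f_0)=\dv\tau$ for a vector field $\tau$. A normal Jacobi field $V$ on a segment $[0,d]$ satisfies $|V(r)|\leqslant e^{-r}|V(0)|+e^{r-d}|V(d)|$. Hence $|\tau|\leqslant C(|df|^2+|df_0|^2)$. Test against $\chi_q$, taken for $v=1$ in the first case and for $v=1+|df|$ in the second. If a point at infinity is fixed and $b$ is its Busemann function, then $\frac12*db$ is a bounded invariant primitive of the volume form, and the same test gives $0$.
\end{proof}

\section{Proof of Theorem~\ref{thA}}\label{s:A}

\subsection{Good faces}\label{ss:plan}
Coxeter polytopes exist in only finitely many dimensions: $n\leqslant995$ by \cite{Pro86,Kho86}, and recently $n\leqslant81$ by \cite{GZ26}. So we may fix $n\geqslant5$.

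A dihedral angle of a $3$-face is determined by the elliptic diagram of the corresponding edge, and a thin pair of facets is a connected component of such a diagram. Hence every dihedral angle of a $3$-face belongs to a finite set $\Theta=\Theta(n)$, unless the edge is cut out of this $3$-face by a thin pair.

Let $K\subset\C$ be a number field containing $\sqrt{-1}$, the numbers $\cos(\pi/m)$ for $m<m_0$, and the numbers $e^{\sqrt{-1}\theta}$ for $\theta\in\Theta$. We also require that every elliptic Gram matrix of order $n-3$ with labels less than $m_0$ is realized by vectors in the standard space $K^{n-3}$. One more condition, depending only on $n$, is imposed in Step~3 of Proposition~\ref{p:three}.

Let $P\subset\HH^n$ be a Coxeter polytope. Its Gram entries are algebraic, by local rigidity \cite{Wei62,GR70}. Let $V$ be the $\Qb$-span of the normals, a quadratic space of dimension $n+1$. For a face $\Phi$, let $V_\Phi\subset V$ be the orthogonal complement of the normals of the facets containing $\Phi$. We often use the following fact:
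\begin{equation}\label{e:hyp}
\text{an element of $\SO(V)$ is determined by its restriction to any hyperplane.}
\end{equation}

Fix $\sigma\in\mathrm{Gal}(\Qb/K)$, and let it act on $V$ through coordinates in an orthonormal basis. Call a set of facets \emph{rigid} if there is $g\in\SO(V)$ with $\sigma e_A=ge_A$ for all its members $A$. This does not depend on the basis, since a change of basis $h$ replaces $g$ by $\sigma(h)gh^{-1}$.

Call a face \emph{good} if its star is rigid, and \emph{bad} otherwise. Faces of a good face are good. For a good face $\Phi$ of dimension at least $2$, the element $g=g_\Phi$ is unique. Two good faces that share a face of dimension at least $2$ have the same element. In particular, this applies to good facets that meet.

If all facets are good, then the set of all facets is rigid, and $\sigma$ fixes the Gram matrix. Since $\sigma$ is arbitrary, this proves Theorem~\ref{thA}.

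\smallskip
\textbf{The plan of the proof.} Suppose that there are bad facets, and \emph{let $F$ be a bad facet with $s_F$ maximal}. By Lemma~\ref{l:kiss}, it meets at most $N_0$ bad facets. We show that $F$ is good in three steps.
\begin{itemize}
\item[(1)] Thin faces intersect $F$ in good faces (Proposition~\ref{p:thin}).
\item[(2)] The automorphism $\sigma$ preserves the volume of each $3$-face of $F$. By Theorem~\ref{thB}, it preserves this face up to the signs of the normals (Proposition~\ref{p:three}).
\item[(3)] In a $4$-face of $F$ these signs must be trivial (Proposition~\ref{p:four}).
\end{itemize}

\subsection{Thin faces}

\begin{proposition}\label{p:thin}
If a thin face $R=F_1\cap F_2$ meets $F$, then $R\cap F$ is good.
\end{proposition}

\begin{proof}
If $\rho(o,R\cap F)\geqslant\varepsilon$, put $\Omega=R\cap F$. Otherwise take $\Omega$ from Lemma~\ref{l:conn}, which applies since $\dim R\geqslant3$. In both cases $\Omega$ is a connected union of facets of $R$, and it meets every side facet that meets $R\cap F$. Moreover, each $y\in\Omega$ satisfies $\rho(o,y)\geqslant\varepsilon$ and $\rho(O,y)\geqslant\rho(O,R\cap F)$.

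Consider the rays that start in $\Omega$, are orthogonal to the plane of $R$, and point into $P$. They are parametrized by $\Omega\times[0,\pi/m]$. Remove the finitely many rays that end at ideal vertices; the parameter space remains connected. Each remaining ray leaves $P$ through a facet disjoint from $R$. Let $\mathcal G$ be the set of facets that are disjoint from $R$ and are hit by these rays.

By Lemma~\ref{l:far}, $s_G>s_F$ for $G\in\mathcal G$, so these facets are good. The exit points form a connected set. Hence any two members of $\mathcal G$ are joined by a chain in $\mathcal G$ in which consecutive facets meet, and the union of their stars is rigid. This union contains $F_1$, $F_2$ and every side facet meeting $\Omega$, because each of these facets contains some of our rays. So it contains $\St(R\cap F)$.
\end{proof}

\subsection{Three-dimensional faces}

\begin{proposition}\label{p:three}
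For every $3$-face $Q$ of $F$ there is $g\in\SO(V)$ such that $ge_A=\sigma e_A$ for all facets $A\supset Q$, and $gV_\Phi=\sigma V_\Phi$ for all $2$-faces $\Phi\subset Q$.
\end{proposition}

\begin{proof}
This is clear if $Q$ is good. By Proposition~\ref{p:thin} we may therefore assume that $Q$ lies in no thin face.

\smallskip
\emph{Step 1. Coordinates.} Over $K$ the form $\det$ is a sum of four squares. So we can choose coordinates $V=M_2(\Qb)\oplus\Qb^{\,n-3}$, with $\sigma$ acting entrywise, such that $V_Q=M_2(\Qb)$ and $e_A\in K^{n-3}$ for all $A\supset Q$. We arrange that the normals of $Q$ are the vectors $u_i^0$ of \S\,\ref{ss:real}. Put $u^k=\sigma^k(u^0)$.

Write the faces of $Q$ as $Q_i=Q\cap B_i$. Call $Q_i$ \emph{marked} if the facet $B_i$ is bad. At most $N_0$ faces are marked.

\smallskip
\emph{Step 2. Cut edges.} For a vertex $v$ of $Q$, let $\mathcal S_v$ consist of the facets containing $Q$ and the facets $B_i$ such that $v$ is a vertex of $Q_i$. Their normals span a hyperplane of $V$.

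If $v$ is finite, then $\sigma$ fixes the Gram matrix of $\mathcal S_v$; for the thin angles this follows from Proposition~\ref{p:thin}. By Witt's theorem $\mathcal S_v$ is rigid, since the determinant can be corrected by a reflection. An ideal vertex $v$ for which $\mathcal S_v$ is not rigid is called \emph{special}. By \eqref{e:hyp}, every other vertex has a unique $g_v\in\SO(V)$ that agrees with $\sigma$ on $\mathcal S_v$. It restricts to an element of $\SO(V_Q)$, and $u_i^1=\pm g_vu_i^0$ for the faces at $v$.

Call an edge of $Q$ \emph{uncut} if its ends $v,w$ are not special and $g_v=g_w$, and \emph{cut} otherwise. We claim that there are at most $N_0^2$ special vertices and at most $5N_0^2$ cut edges.

If an ideal vertex $v$ lies on two adjacent unmarked faces $Q_i,Q_j$, then $\mathcal S_v\subset\St(B_i)\cup\St(B_j)$ is rigid. So a special vertex lies on two marked faces. Two faces share at most two vertices, which gives the first bound. Next, let $v$ be a non-special vertex of an unmarked face $Q_i$. Then $g_v=g_{B_i}$ by \eqref{e:hyp}, because the normals of $Q_i$ and its two neighbours at $v$ are linearly independent. So a cut edge lies on two marked faces or ends at a special vertex. This gives the second bound.

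By Proposition~\ref{p:thin} and \eqref{e:hyp}, an edge lying in a thin face is uncut. So the angles at cut edges, and those at edges with an ideal end, belong to $\Theta$.

The uncut edges divide the non-special vertices into connected \emph{classes}. For each class $c$, lift the common element $g_v|_{V_Q}$ to $g_c\in\GG(\Qb)$. We may assume that there is a cut edge, since otherwise $Q$ is good. Then each class contains an end of a cut edge.

\smallskip
\emph{Step 3. A variety from a finite list.} Let $v$ be an ideal vertex. There is $k_v\in\GG(\Qb)$ that makes all $k_v\cdot u_i^0$ at $v$ upper triangular, with diagonals $(a_{vi},a_{vi}^{-1})$ and with one of the $a_{vi}$ equal to $1$. For adjacent faces, $a_{vi}/a_{vj}=-e^{\pm\sqrt{-1}\theta_{ij}}$. So the $a_{vi}$ have modulus $1$ and belong to a finite subset of $K$ depending only on $n$. In particular, $\sigma^k(k_v)$ brings $u^k$ to the same form.

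In upper half-space coordinates $(\zeta,h)$, these matrices act by Euclidean motions of $\zeta$, and the cusp of $Q$ at $v$ is the product of a polygon and a half-line. Call a map from this cusp to $X$ \emph{standard} if it has the form
$$(\zeta,h)\mapsto\bigl((\phi_+(\zeta),h),(\phi_-(\zeta),h)\bigr)$$
with $\phi_\pm$ piecewise affine. Such a map is Lipschitz.

Each $u^k$ is a complex realization of $Q$. Indeed, $\sigma$ fixes all $\cos\theta_{ij}$. At a finite vertex the three submanifolds $Y(u_i^k)$ have a common point, since this holds for $u^0$ and the two triples are congruent. In the cusps use standard maps, in the coordinates given by $\sigma^k(k_v)$. Then extend over the edges, the faces and the interior, using the convexity of the $Y(u_i^k)$ and of their intersections.

Let $\mathcal Z$ be the following complex variety. A point consists of vectors $x_i,x_i'\in\SL_2(\C)$ for each face containing a cut edge, an element $\gamma_c\in\GG$ for each class, and elements $\kappa_v,\kappa_v'\in\GG$ for each special vertex. The conditions are:
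\begin{itemize}
\item[(a)] $(x_i,x_j)=(x_i',x_j')=-\cos\theta_{ij}$ for each cut edge $Q_i\cap Q_j$;
\item[(b)] $x_i'=\pm\gamma_c\cdot x_i$ if $Q_i$ contains a cut edge with an end in $c$;
\item[(c)] $\kappa_v\cdot x_i$ and $\kappa'_v\cdot x'_i$ are upper triangular with diagonal $(a_{vi},a_{vi}^{-1})$ for each face at a special vertex $v$.
\end{itemize}
The number of variables is bounded in terms of $n$, and the constants come from a finite set. So only finitely many varieties can arise, whatever $P$, $Q$, $K$ and $\sigma$ are. \emph{The last condition on $K$ is that all irreducible components of all these varieties are defined over $K$.}

The data $(u^0,u^1,g_c,k_v,\sigma k_v)$ give a point $z_0\in\mathcal Z$. All points $\sigma^kz_0$ lie on one irreducible component, so they can be joined by piecewise smooth paths in $\mathcal Z$.

\smallskip
\emph{Step 4. The difference of volumes.} For a class $c$, take the union of its vertices, its uncut edges, and the faces all of whose edges are among these. Remove from $Q$ disjoint regular neighbourhoods $U_c$ of these unions. Let $Q^*$ be the rest, and let $S_c$ be the frontier of $U_c$. Then $Q^*$ is compact apart from the cusps at the special vertices. It meets only those edges that are cut, and only those faces that contain a cut edge.

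Given $z\in\mathcal Z$, choose piecewise smooth maps $f,f'\colon Q^*\to X$ such that
$$f(Q_i\cap Q^*)\subset Y(x_i),\qquad f'(Q_i\cap Q^*)\subset Y(x_i'),\qquad f'=\gamma_cf\ \text{ on }S_c,$$
and such that $\kappa_vf$ and $\kappa_v'f'$ are standard in the cusps. They exist by (a)--(c). They can be built by geodesic coning from the images of the vertices of a triangulation, and so can be chosen to vary piecewise smoothly along a path in $\mathcal Z$. Put
$$\Delta=\int_{Q^*}(f^*\omega-f'^*\omega).$$
If $z=\sigma^kz_0$, extend $f$ to an admissible map for $u^k$, and extend $f'$ by $\gamma_cf$ on $U_c$. Then $f'$ is admissible for $u^{k+1}$. Hence
\begin{equation}\label{e:delta}
\Delta=\vol(u^k)-\vol(u^{k+1})\qquad\text{at }z=\sigma^kz_0.
\end{equation}

We claim that $\Delta$ is constant along paths. This is a form of the Schl\"afli formula, and we prove it directly. A Killing field $\xi$ on $\HH^3$ satisfies $\curl\curl\xi=-4\xi$, so $-\frac14(\curl\xi)^\flat$ is a primitive of $\iota_\xi\vol$. This gives a $\GG$-equivariant linear map $\xi\mapsto\alpha_\xi$ from the Lie algebra of $\GG$ to $1$-forms on $X$, with $d\alpha_\xi=\iota_\xi\omega$. If $\xi$ preserves some $Y(x)$, then $\alpha_\xi$ restricts to zero on it, since the contributions of the two factors cancel.

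The derivative of $\int_{Q^*} f^*\omega$ is the integral of $f^*\iota_{\dot f}\omega$ over $\partial Q^*$. The submanifold $Y(x_i)$ moves by the Killing field $\xi_i=(\dot x_ix_i^{-1},0)$, and $\omega$ vanishes on it. So the face $Q_i\cap Q^*$ contributes the integral of $f^*\alpha_{\xi_i}$ over its boundary. The same holds for $f'$ and $\xi'_i$. The surface $S_c$ contributes $-\int_{\partial S_c}f'^*\alpha_{\xi_c}$ to $\dot\Delta$, where $\xi_c=\dot\gamma_c\gamma_c^{-1}$. We collect the terms along each arc.

\begin{itemize}
\item On a cut edge the integrand for $f$ is $f^*\alpha_{\xi_i-\xi_j}$. By (a), the pair $(x_i,x_j)$ stays in one $\GG$-orbit, so its velocity is induced by a single Killing field $\xi$. Then $\xi_i-\xi$ preserves $Y(x_i)$ and $\xi_j-\xi$ preserves $Y(x_j)$. Hence the integrand is zero. The same holds for $f'$.
\item On an arc of $S_c\cap Q_i$ the integrand is $f'^*\alpha_\xi$ with $\xi=\mathrm{Ad}(\gamma_c)\xi_i+\xi_c-\xi_i'$. By (b), this field preserves $Y(x_i')$. Hence the integrand is zero.
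\item Truncate the cusp at a special vertex $v$ at height $H$. The image of the cross-section has size $O(1/H)$. On it, $\dot f$ differs from $\xi_v=-\kappa_v^{-1}\dot\kappa_v$ by $O(1/H)$. By (c), up to a field preserving $Y(x_i)$, the field $\xi_i-\xi_v$ is a horizontal translation in the coordinates given by $\kappa_v$. For such a translation $|\alpha|=O(1/H)$. So the cross-section and its boundary contribute $O(H^{-2})$, and likewise for $f'$.
\end{itemize}
Letting $H\to\infty$ proves the claim.

\smallskip
\emph{Step 5. Conclusion.} By Steps 3 and 4, the differences \eqref{e:delta} are equal for all $k$. Since $u^r=u^0$ for some $r\geqslant1$, they are all zero. So $\vol(u^1)=\vol(Q)$. Theorem~\ref{thB} gives $g\in\SO(V_Q)$ with $\sigma u_i^0=\pm gu_i^0$ for all $i$; it is defined over $\Qb$ because the $u_i^0$ span $V_Q$. Extend $g$ by the identity on $V_Q^\perp$.
\end{proof}

\subsection{Four-dimensional faces}

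\begin{proposition}\label{p:four}
Every $4$-face $T$ of $F$ is good.
\end{proposition}

\begin{proof}
Let $T_i=T\cap B_i$ be the facets of $T$, and let $g_i$ be given by Proposition~\ref{p:three} for $T_i$. Write $V_i=V_{T_i}$, $V_{ij}=V_i\cap V_j$, and $h_i=g_i|_{V_i}$.

Suppose that $T_i\cap T_j$ is a polygon. Then $h_j^{-1}h_i$ is an isometry of $V_{ij}$ that preserves the plane of each side of this polygon. So each side normal is an eigenvector with eigenvalue $\pm1$. The Gram matrix of the polygon is indecomposable, hence $h_i=\pm h_j$ on $V_{ij}$. Thus there is a linear map $h_{ij}\colon V_T\to\sigma V_T$, unique up to sign, that restricts to $\pm h_i$ and to $\pm h_j$.

Let $T_i\cap T_j\cap T_k$ be an edge. Change the signs of $h_i,h_j,h_k$ so that they agree on the plane of this edge. They then agree on $V_{ij}$, $V_{ik}$ and $V_{jk}$. Since $V_k=V_{ik}+V_{jk}$, the map $h_{ij}$ also restricts to $\pm h_k$. So $h_{ij}=\pm h_{ik}=\pm h_{jk}$. This map is an isometry, because $V_T=V_{ij}+V_{ik}+V_{jk}$ and any two summands lie in one of $V_i,V_j,V_k$.

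Any two $2$-faces of $T$ are joined by a chain of $2$-faces in which consecutive ones share an edge. Hence there is one isometry $h\colon V_T\to\sigma V_T$ with $h|_{V_i}=\pm h_i$ for all $i$. Extend it to an isometry $g$ of $V$ by $ge_A=\sigma e_A$ for $A\supset T$. Since $\dim V_T=5$, we can choose the sign of $h$ so that $\det g=1$.

The element $g_i^{-1}g$ is the identity on $V_T^\perp$, is $\pm1$ on the $4$-dimensional space $V_i$, and has determinant $1$. So it is the identity on all of $V_i^\perp$. This space contains $e_{B_i}$. Therefore $ge_{B_i}=g_ie_{B_i}=\sigma e_{B_i}$ for all $i$, and $\St(T)$ is rigid.
\end{proof}

\subsection{End of the proof of Theorem~\ref{thA}}
We have $\dim F\geqslant4$. Any two $4$-faces of $F$ are joined by a chain of $4$-faces in which consecutive ones share a $3$-face. So all of them have the same element $g_T$. Every facet meeting $F$ meets some $4$-face of $F$. Hence $F$ is good, a contradiction. \qed

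\subsection{Proof of Corollary~\ref{cor}}
All trace fields lie in the field of Theorem~\ref{thA}, which has finitely many subfields. This field contains $\cos(\pi/m)$ for only finitely many $m$. \qed

\section{Proof of Theorem~\ref{thB}}\label{s:B}

We keep the notation of \S\,\ref{ss:real}. We shall find sections whose Jacobian is, in the limit, at most $1$. They are critical points of an energy close to $\int(\lambda_1+\lambda_2+\lambda_3)$, where $\lambda_1\geqslant\lambda_2\geqslant\lambda_3$ are the singular values of $df$. We write
$$j=(\lambda_1\lambda_2\lambda_3)^{1/3},\qquad S=\lambda_1\lambda_2+\lambda_1\lambda_3+\lambda_2\lambda_3\geqslant3j^2.$$

By Lemma~\ref{l:vol} we may assume that the monodromy fixes no point at infinity. Then every sequence of sections $f_q$ with $df_q$ bounded in $L^1(M)$ has a subsequence converging in $L^1_{\rm loc}$. Indeed, the Poincar\'e inequality on a large compact domain in the universal cover gives points $y_q\in\HH^3$ at bounded mean distance from $f_q$. Generators of the monodromy move them by bounded distances, so they cannot tend to infinity.

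\subsection{Harmonic sections near the singular set}
The next lemma is the only place where the inequalities $\theta_{ij}\leqslant\pi/2$ are essential.

\begin{lemma}\label{l:harm}
Let $f$ be a section with $df\in L^2$ that is harmonic outside $\Sigma$ near a point of $\Sigma$. Then $df$ is bounded near this point.
\end{lemma}

\begin{proof}
First take an interior point of an edge with cone angle $\vartheta\leqslant\pi$. Use cylindrical coordinates $(r,\phi,z)$ centred at it. The distance from $f$ to a point on the axis of the monodromy is a subharmonic $W^{1,2}$ function. Since $\Sigma$ has zero capacity, it is locally bounded. The interior gradient estimate for harmonic maps to $\HH^3$ then gives $|df|\leqslant C/r$.

Let $w$ be the complex coordinate of $f$ in the hyperboloid model that is orthogonal to the axis. Let $\zeta$ be the arc length coordinate of the projection of $f$ to the axis. Then
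$$\Delta w=|df|^2w,\qquad \dv\bigl((1+|w|^2)\nabla\zeta\bigr)=0.$$
The angular frequencies of $w$ are $\pm(1+2\pi k/\vartheta)$, $k\in\mathbb Z$. They have modulus at least $1$, because $\vartheta\leqslant\pi$.

Let $v$ be any bounded function with frequencies of modulus at least $1$ and with $\mathrm{Re}(\bar v\Delta v)\geqslant-C|v|$. We claim that $|v|=O(r)$. The function $H=(\int|v|^2d\phi)^{1/2}$ satisfies $(\Delta-\sinh^{-2}r)H\geqslant-C$. For small $r$,
$$(\Delta-\sinh^{-2}r)(r-r^2+z^2)\leqslant-\tfrac12,\qquad(\Delta-\sinh^{-2}r)\,r^{-1/2}\leqslant0.$$
The maximum principle gives $H\leqslant C'(r-r^2+z^2)+\epsilon r^{-1/2}$ for every $\epsilon>0$. Moving the centre along the edge, we get $H=O(r)$. Since $\Delta|v|\geqslant-C$, the mean value inequality proves the claim.

Thus $w=O(r)$ and $\Delta w=O(1/r)$, so $\nabla w$ is bounded. It follows that $\Delta\zeta$ is bounded. Let $\zeta_0$ be the mean of $\zeta$ over $\phi$. The claim applies to $\zeta-\zeta_0$, so this function has bounded gradient. We may regard $\zeta_0$ as a bounded axially symmetric function on a domain in $\HH^3$, with bounded Laplacian off the axis. It is therefore $C^1$. So $df$ is bounded.

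Now take a finite vertex, and let $r$ be the distance to it. The Bochner formula and the refined Kato inequality $|\nabla df|^2\geqslant\frac32|\nabla|df||^2$ show that $v=|df|^{1/2}$ satisfies $\Delta v\geqslant-v$. This holds across the open edges, where $v$ is locally bounded. Since $v\in L^4$, the mean value inequality on annuli gives $v=O(r^{-3/4})$. The functions $r/\sinh r$ and $1/\sinh r$ are positive solutions of $\Delta v=-v$. Hence $v\leqslant(Cr+\epsilon)/\sinh r$ for every $\epsilon>0$, and $v$ is bounded.
\end{proof}

\subsection{The energy}
Fix a smooth even function $\psi$ on $(-1,1)$ with $\psi''>0$ and $\psi(\mu)=-\log(1-\mu)$ for $\mu\geqslant1/2$. Let $0<\delta<1/4$. Unless stated otherwise, the constants $c,C>0$ below do not depend on $\delta$.

Consider the real $3\times3$ matrices whose singular values $\mu_i<1$ satisfy $\sum\psi(\mu_i)\leqslant-3\log\delta$. An even symmetric convex function of the singular values is a convex function of the matrix \cite{Lew95}. So these matrices form a smooth convex body of positive curvature. Let $N$ be its support function. It is a norm, smooth away from $0$, and $N^2$ is uniformly convex.

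Let $Z$ have singular values $\lambda_i$. The gradient $DN(Z)$ is the point of the body at which $Z$ is an outer normal. It has the same singular frames as $Z$, and its singular values satisfy $\lambda_i=\kappa\psi'(\mu_i)$ for some $\kappa>0$. Since $\mu_1\geqslant1-\delta$, we have $\kappa\leqslant\delta\lambda_1$. Hence
\begin{equation}\label{e:mu}
\lambda_1/2\leqslant N\leqslant3\lambda_1,\qquad\mu_2\geqslant c\min\{1,\lambda_2/(\delta\lambda_1)\}.
\end{equation}
On the cone $\lambda_3>2\delta\lambda_1$ all $\mu_i$ exceed $1/2$. There $1-\mu_i=\kappa/\lambda_i$, and so $\kappa=\delta j$. Let $Z=U\varphi$ be the polar decomposition, with $U$ orthogonal and $\varphi$ positive. On this cone,
\begin{equation}\label{e:N}
N=\lambda_1+\lambda_2+\lambda_3-3\delta j,\qquad DN=U(I-\delta j\varphi^{-1}),
\end{equation}
and, in singular frames,
\begin{equation}\label{e:hess}
D^2N(H,H)\geqslant\delta j\biggl[\frac13\sum_{i<k}\Bigl(\frac{H_{ii}}{\lambda_i}-\frac{H_{kk}}{\lambda_k}\Bigr)^2+\sum_{i\ne k}\frac{H_{ik}^2}{\lambda_i\lambda_k}\biggr].
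\end{equation}
Indeed, the diagonal part comes from differentiating \eqref{e:N}. On symmetric and skew off-diagonal matrices, the eigenvalues of $D^2N$ are respectively
$$\frac{\mu_i-\mu_k}{\lambda_i-\lambda_k}=\frac{\delta j}{\lambda_i\lambda_k}\qquad\text{and}\qquad\frac{\mu_i+\mu_k}{\lambda_i+\lambda_k}\geqslant\frac{\delta j}{\lambda_i\lambda_k}.$$

Define $L$ by $\log(1+L)=\delta^{-2}$. Put $m(t)=t$ for $t\leqslant1$ and $m(t)=\delta^{-2}/\log(1+L/t)$ for $t\geqslant1$. Then
\begin{equation}\label{e:m}
m\geqslant1\quad\text{and}\quad0<tm'/m\leqslant\min\{1,\delta^2m\}\qquad\text{for }t>1.
\end{equation}
The energy density is $W(Z)=\int_0^{N(Z)}m(t)\,dt$. It is uniformly convex and has a Lipschitz gradient, with constants depending on $\delta$. Independently of $\delta$,
\begin{equation}\label{e:W}
N-\tfrac12\leqslant W\leqslant\tfrac12N^2,\qquad\langle DW(Z),Z\rangle\leqslant2W(Z).
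\end{equation}

\subsection{Critical sections}
Let $\Pi$ be a tensor with the same singular frames as $df$ and with singular values $p_i$. Put
$$\mathcal D=\langle\nabla\Pi,\nabla df\rangle,\qquad\mathcal E=\sum_{i\ne k}p_i\lambda_i\lambda_k^2.$$

\begin{proposition}\label{p:sol}
For each $\delta$ there is a section $f$ with $df,\nabla df\in L^2(M)$ such that $\Pi=DW(df)$ satisfies $\dv\Pi=0$ on $M^\circ$, and
$$\int_M\bigl(W(df)+\mathcal D+\mathcal E\bigr)\leqslant C.$$
\end{proposition}

\begin{proof}
Put $W_q=(1-t_q)W+t_q|Z|^2/2$, with $t_q$ from Lemma~\ref{l:cut}. By convexity and the compactness noted above, $\int W_q(df)$ has a minimizer $f=f_q$. Comparison with a Lipschitz section bounds its energy independently of $\delta$ and $q$. The tensor $\Pi=DW_q(df)$ has zero divergence. Near $\Sigma$ the section $f$ is harmonic, so $df$ is locally bounded there by Lemma~\ref{l:harm}. In the next two paragraphs the constants may depend on $\delta$.

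\emph{Interior regularity.} We have $\Pi=df\circ A$, where $A$ is symmetric, bounded and uniformly positive. So the distance from $f$ to a fixed point is locally a subsolution of $\dv(A\nabla\,\cdot\,)$, and $f$ is locally bounded. In a small ball, let $f^1$ be the composition of $f^0=f$ with an isometry at distance $h$ from the identity. Let $f^s$ be the geodesic homotopy, let $v=\partial_sf^s$, and let $\Pi^s=DW_q(df^s)$. The target has negative curvature and $W_q$ is uniformly convex, so
$$\partial_s\langle\Pi^s,\nabla v\rangle\geqslant c|\nabla v|^2,\qquad|\nabla_s\Pi^s|\leqslant C|\nabla v|.$$
Test the equations for $f^0$ and $f^1$ with $\chi^2v$, where $\chi$ is a cutoff, and subtract. The dependence of $W_q$ on the point gives an error $O(h)\int|df^1||\nabla(\chi^2v)|$ at $s=1$. Since $v$ is bounded, the Jacobi equation bounds $|\nabla v|^2$ at $s=1$ by a multiple of $\int_0^1|\nabla v|^2ds$, so the error can be absorbed. We get $\int\chi^2\int_0^1|\nabla v|^2ds=O(h^2)$. As $\nabla_sdf^s=\nabla v$, this gives first $|df|\in W^{1,2}_{\rm loc}\subset L^6_{\rm loc}$, and then $f\in W^{2,2}_{\rm loc}(M^\circ)$.

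\emph{The limit $q\to\infty$.} Let $\chi\geqslant0$ be Lipschitz with compact support in $M^\circ$. Pair the Weitzenb\"ock formula for $df$ with $\chi^2\Pi$, and use $\dv\Pi=0$. The curvature of the target contributes $\mathcal E$, and that of $M^\circ$ contributes $-2\langle\Pi,df\rangle$. Thus
\begin{equation}\label{e:boch}
\int\chi^2\bigl(\mathcal D+\mathcal E-2\langle\Pi,df\rangle\bigr)\leqslant C\int\chi|\nabla\chi||df||\nabla df|.
\end{equation}
Here $\mathcal D\geqslant c|\nabla df|^2-C|\nabla t_q||df||\nabla df|$. Apply the inequality of Lemma~\ref{l:cut} to $\chi|df|$. For large $q$ we obtain
$$\int\chi^2|\nabla df|^2\leqslant C\int(\chi^2+|\nabla\chi|^2)|df|^2,$$
with $C$ independent of $q$. By Lemma~\ref{l:cut} we can let $\chi\to1$ so that $\|\,|df|\nabla\chi\|_{L^2}\to0$. Hence $\nabla df_q$ is bounded in $L^2(M)$. A subsequence of $f_q$ converges strongly in $W^{1,2}_{\rm loc}(M^\circ)$. Its limit $f$ satisfies $df,\nabla df\in L^2(M)$ and $\dv DW(df)=0$.

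The energy $\int W(df)$ of the limit is bounded independently of $\delta$. Apply \eqref{e:boch} to $f$ and $\Pi=DW(df)$, for which $\mathcal D\geqslant0$, and let $\chi\to1$ again. By \eqref{e:W}, $\int(\mathcal D+\mathcal E)\leqslant4\int W(df)$.
\end{proof}

For this section, \eqref{e:mu} and \eqref{e:m} give
\begin{equation}\label{e:E}
\mathcal E\geqslant c\min\{\lambda_1^2\lambda_2,\ \lambda_1\lambda_2^2/\delta\}\qquad\text{where }\lambda_1\geqslant2.
\end{equation}
In particular $J=J(f)$ is integrable. By Lemma~\ref{l:vol}, $\int_MJ=2\vol(u)$.

\subsection{The main estimate}
Let $0<\gamma<1$ and $\delta\leqslant\gamma^3/4$. For $a\in\{1/2,1\}$ put
$$\beta=(1-\gamma\lambda_1/j)_+,\qquad\eta=(j-a)_+\,\beta^2.$$
Then $\eta$ is a Lipschitz function of $df$. Where $\eta>0$ we have $\lambda_3\geqslant\gamma^3\lambda_1$ and $N>1$, so \eqref{e:N}--\eqref{e:m} apply. Constants $C_\gamma$ may depend on $\gamma$, but not on $\delta$.

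\begin{proposition}\label{p:main}
The section of Proposition~\ref{p:sol} satisfies
$$\int_M\eta\,(S-3)\leqslant C\gamma+C_\gamma\delta.$$
\end{proposition}

\begin{proof}
All pointwise statements hold almost everywhere on $\{\eta>0\}$. We write them in an orthonormal eigenframe $e_1,e_2,e_3$ of $\varphi$, where $df=U\varphi$.

\smallskip
\emph{Step 1. A curvature identity.} Pull back the connection of the target by the isometry $U$. This gives a metric connection $\nabla+\Gamma$ on $TM^\circ$. Its components $\Gamma_{ikl}=\langle\Gamma_ie_k,e_l\rangle$ are skew in $k,l$, and its scalar curvature is $-2S$. Put $w=\sum_k\Gamma_ke_k=U^{-1}\dv U$. The curvatures of the two connections differ by $d^\nabla\Gamma+\Gamma\wedge\Gamma$. Contracting gives
\begin{equation}\label{e:scal}
-2S=-6+2\dv w-|w|^2+\sum_{i,k,l}\Gamma_{ikl}\Gamma_{kil}.
\end{equation}
With $(x,y,z)=(\Gamma_{123},\Gamma_{231},\Gamma_{312})$, the last sum equals
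$$\sum_{i,l}\Gamma_{iil}^2-2(xy+yz+zx).$$

The symmetry of $\nabla df$ says that $(\nabla_i\varphi)e_k+\Gamma_i\varphi e_k$ is symmetric in $i,k$. Pair this vector with $e_l$ and alternate over $i,k,l$. The terms with $\nabla\varphi$ drop out, and we get
$$(\lambda_2+\lambda_3)x+(\lambda_1+\lambda_3)y+(\lambda_1+\lambda_2)z=0.$$
So $(x,y,z)$ is orthogonal to $(\lambda_1,\lambda_2,\lambda_3)$ with respect to the form $xy+yz+zx$. This form has exactly one positive square, and it is positive on $(\lambda_1,\lambda_2,\lambda_3)$. Hence $xy+yz+zx\leqslant0$, and the last sum in \eqref{e:scal} is non-negative. Therefore
\begin{equation}\label{e:int}
\int\eta\,(S-3)\leqslant\int\Bigl(\langle\nabla\eta,w\rangle+\tfrac12\eta|w|^2\Bigr).
\end{equation}

To justify the integration, multiply $U$ by a smooth function of $df$ that equals $1$ near the support of $\eta$ and vanishes near the singular matrices. This gives a bounded $W^{1,2}$ tensor on $M^\circ$. View it as a system of vector fields $U_b$ indexed by an orthonormal frame of the target. Commuting derivatives expresses $\dv\sum_b(\nabla_{U_b}U_b-U_b\dv U_b)$ through curvature and terms quadratic in $\nabla U$. By approximation this holds weakly for bounded $W^{1,2}$ tensors. On $\{\eta>0\}$ the vector field equals $-2w$, and the identity is \eqref{e:scal}. Test it with $\chi\min\{\eta,k\}$, let $k\to\infty$, and then let $\chi\to1$. The term with $\nabla\chi$ tends to zero by Lemma~\ref{l:cut}, since $\eta\leqslant|df|$ and $w\in L^2$ on $\{\eta>0\}$.

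\smallskip
\emph{Step 2. The equation.} Write $m=m(N(df))$. The Piola identity $\dv(j^3U\varphi^{-1})=0$ and \eqref{e:N} turn the equation $\dv(m\,DN)=0$ into
\begin{equation}\label{e:w}
w=-2\delta\varphi^{-1}\nabla j-(I-\delta j\varphi^{-1})\nabla\log m.
\end{equation}
Put $b=\mathcal D/(m\delta j)$ and $l_{ik}=(\nabla_kdf)_{ii}/\lambda_i$. We have $\mathcal D\geqslant m\sum_kD^2N(\nabla_kdf,\nabla_kdf)$ and $(\nabla_kdf)_{ii}=(\nabla_idf)_{ik}$. So \eqref{e:hess} gives
\begin{equation}\label{e:l}
(l_{ik}-l_{i'k})^2\leqslant3b\quad\text{for all }i,i',k,\qquad l_{ik}^2\leqslant\frac{\lambda_k}{\lambda_i}\,b\quad\text{for }i\ne k.
\end{equation}
In particular, $|\nabla j|+|\nabla\eta|+|\nabla N|\leqslant C_\gamma j\sqrt b$. Put $\theta=Nm'/m$, so that $|\nabla\log m|\leqslant C_\gamma\theta\sqrt b$. By \eqref{e:m},
\begin{equation}\label{e:err}
|\nabla\eta||\nabla\log m|+\eta|w|^2\leqslant C_\gamma(\theta+\delta^2)\,jb\leqslant C_\gamma\delta\,\mathcal D.
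\end{equation}

\smallskip
\emph{Step 3. The principal term.} It remains to bound $-2\delta\langle\varphi^{-1}\nabla j,\nabla\eta\rangle$. Put
$$x_k=\partial_k\log j=\tfrac13\sum_il_{ik},\qquad y_k=\partial_k\log\lambda_1=l_{1k},\qquad s=\gamma\lambda_1/j\leqslant1.$$
Then $\partial_k\eta=\beta^2jx_k+2(j-a)\beta s(x_k-y_k)$. Dropping the first term and using $-x(x-y)\leqslant y^2/4$ gives one bound for $-x_k\partial_k\eta$. Completing the square in $\beta x_k$ gives another. Together,
$$-x_k\partial_k\eta\leqslant js\min\{y_k^2,(x_k-y_k)^2\}.$$
By \eqref{e:l}, this minimum is at most $3b\lambda_k/\lambda_1$: use the second entry for $k=1$ and the first for $k\ne1$. Hence
$$-2\delta\langle\varphi^{-1}\nabla j,\nabla\eta\rangle=-2\delta\sum_k\frac{j}{\lambda_k}\,x_k\partial_k\eta\leqslant18\,\delta j^2s\,b/\lambda_1\leqslant18\gamma\,\mathcal D.$$
Insert this, \eqref{e:w} and \eqref{e:err} into \eqref{e:int}, and use $\int\mathcal D\leqslant C$.
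\end{proof}

\subsection{The inequality}
Let $\gamma\to0$ along a sequence, and choose $\delta$ so that $C_\gamma\delta\to0$. From now on $f_q$ denotes the corresponding sequence of sections from Proposition~\ref{p:sol}.

On the set $\{j<2\gamma\lambda_1\}$ we have $|J|\leqslant\min\{2\gamma\lambda_1^2\lambda_2,\lambda_1\lambda_2^2\}$, and $|J|\leqslant(4\gamma)^3$ if $\lambda_1<2$. So \eqref{e:E} gives
\begin{equation}\label{e:deg}
\int_{\{j<2\gamma\lambda_1\}}|J|\leqslant C(\gamma+\delta)\to0.
\end{equation}
On the complement, $\beta\geqslant1/2$. Proposition~\ref{p:main} with $a=1$, together with $S\geqslant3j^2$, shows that the integral of $(j-1)_+(j^2-1)$ over the complement tends to $0$. Since $M$ has finite volume,
\begin{equation}\label{e:J}
\int_M(|J(f_q)|-1)_+\to0.
\end{equation}
Hence $2\vol(u)=\int_MJ(f_q)\leqslant2\vol(Q)+o(1)$, which proves the inequality.

\subsection{The case of equality}
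Suppose that $\vol(u)=\vol(Q)$. Then \eqref{e:J} gives $J(f_q)\to1$ in $L^1$. By \eqref{e:deg}, $\beta\geqslant1/2$ outside a set whose measure tends to $0$.

Apply Proposition~\ref{p:main} with $a=1/2$. The negative part of the integrand is bounded and tends to $0$ in measure. So the positive part tends to $0$ in $L^1$, and $S\to3$ in measure. Since also $j\to1$, each product $\lambda_i\lambda_k$ with $i\neq k$ tends to $1$ in measure. By \eqref{e:E},
$$\lambda_1\lambda_2\leqslant4+C\mathcal E^{2/3}+C(\delta\mathcal E\lambda_1)^{1/2},$$
and $\int\lambda_1\leqslant C$ by \eqref{e:W}. So $\lambda_1\lambda_2$ is uniformly integrable, and $\lambda_1\lambda_2\to1$ in $L^1$.

Pass to a subsequence such that $f_q$ converges almost everywhere to a measurable section $f$. Fix a point of $M^\circ$. For almost every small ball $B$ centred at it, we have $\int_{\partial B}\lambda_1\lambda_2\to\mathrm{area}(\partial B)$ along a further subsequence. Let $d_q\colon\HH^3\to\mathbb Z$ be the degree function of $f_q|_B$. By Stokes' formula, its total variation is at most $\int_{\partial B}\lambda_1\lambda_2$. Since $J(f_q)\to1$ in $L^1$, the measures $d_q\vol$ converge to $f_*(\vol|_B)$.

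By compactness in $BV$, the latter measure has an integer valued density $d\geqslant0$. Its integral is $\vol(B)$, and its total variation is at most $\mathrm{area}(\partial B)$. Apply the isoperimetric inequality in $\HH^3$ to the sets $\{d\geqslant k\}$. The isoperimetric profile is strictly subadditive, so $d$ is the indicator function of a ball of the same radius as $B$.

Two nearby points of approximate continuity of $f$ lie inside such a ball $B$ whose diameter is arbitrarily close to their distance. So $f$ has a locally $1$-Lipschitz representative. The image of a small ball is then the ball of the same radius about the image of its centre. Disjoint balls inside a small ball have images with disjoint interiors, because the densities add up to at most $1$. So $f$ does not decrease small distances either, and it is a local isometry of $M^\circ$. It preserves orientation, since $\int_MJ(f)=2\vol(u)>0$ by Lemma~\ref{l:vol}.

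As an admissible map, $f$ therefore has the form $x\mapsto g(x,x^{-1})$ with $g\in\GG$. So $Y(u_i)$ and $Y(g\cdot u_i^0)$ both contain $f(Q_i)$. Two orientation preserving isometries of $\HH^3$ that agree on an open subset of a plane are equal. Hence $u_i=\pm g\cdot u_i^0$ for all $i$. This completes the proof of Theorem~\ref{thB}. \qed

\end{document}
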